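\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{construction}[equation]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BPn}{BP\langle n\rangle}
\DeclareMathOperator{\tmf}{tmf}
\DeclareMathOperator{\Tmf}{Tmf}
\DeclareMathOperator{\taf}{taf}
\DeclareMathOperator{\TAF}{TAF}
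\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title{Connective Models for Topological Automorphic Forms\\ of Height $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every height $n\geq 2$ and every prime $p\geq n+2$, we realize rings of holomorphic automorphic forms for $U(1,n-1)$ as the homotopy rings of connective $E_\infty$-ring spectra. We deduce that, for every such $n$ and a set of primes of density one, some finite sum of even suspensions of the $p$-completion of $\BPn$ is an $E_\infty$-ring spectrum. For $\BPn$ itself this is known to be impossible once $n\geq 4$.
\end{abstract}

\tableofcontents

\section{Introduction}
Much of chromatic homotopy theory at heights $1$ and $2$ runs through $ku$ and the spectra $\tmf_1(N)$. These are connective $E_\infty$-rings, and their homotopy rings are finitely generated and concentrated in even degrees. This article constructs spectra with the same properties at every height, at primes that are large compared to the height.

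The usual substitute at height $n$ is the truncated Brown--Peterson spectrum $\BPn$. For $n=2$ it has an $E_\infty$-form at the primes $2$ and $3$ \cite{LN,HL}, and it always has an $E_3$-form \cite{HW}. However, Lawson \cite{La18} and Senger \cite{Se} proved that for $n\geq 4$ it has no $E_\infty$-form at any prime.

A second candidate comes from arithmetic. Behrens and Lawson \cite{BL} attach an $E_\infty$-ring $\TAF(X)$ of topological automorphic forms to a Shimura variety $X/\Z_p$ of type $U(1,n-1)$. It comes with a descent spectral sequence
\[H^i(X;\omega^{k})\Rightarrow \pi_{2k-i}\TAF(X).\]
For compact $X$, the zero-line is the ring
\[M_*(X)=\bigoplus_{k\geq 0}H^0(X;\omega^{k})\]
of holomorphic automorphic forms over $\Z_p$. The problem of finding good connective versions of $\TAF$ is discussed by Behrens and Hopkins \cite{BH}. The ordinary connective cover does not serve, because higher cohomology also contributes to nonnegative degrees.

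For modular curves, the only such contribution is $\pi_1\Tmf_1(N)=H^1(\omega)$. Meier \cite{Me}, following an idea of Lawson \cite{La15}, defines $\tmf_1(N)$ by removing this group with a pullback of Postnikov sections. Hill and Lawson \cite{HL} use such pullbacks for Shimura curves of small discriminant. At height $3$, von Bodecker and Thyssen \cite{vBT} construct Landweber exact genera with values in automorphic forms. In general $X$ has dimension $n-1$, and the unwanted classes may lie in many degrees, including degrees that contain automorphic forms. We separate the two kinds of classes by the action of the Adams operations attached to $\mu=\mu_{p-1}\subset\Z_p^\times$.

The Shimura varieties we use are the compact ones attached to division algebras, at neat level (Construction \ref{constr:Shimura}). They exist for every $n\geq2$ and every prime. Our first result is Theorem \ref{thm:taf}.

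\begin{thm}\label{thm:A}
Let $X/\Z_p$ be such a Shimura variety of type $U(1,n-1)$, and let $p\geq n+2$. There is a connective $E_\infty$-ring $\taf(X)$ with an $E_\infty$-map to $\TAF(X)$ that induces isomorphisms
\[\pi_{2*}\taf(X)\cong M_*(X),\qquad \pi_{2*+1}\taf(X)=0.\]
The map is $\mu$-equivariant, and as such it is essentially unique. It is functorial for change of level and for prime-to-$p$ Hecke translations.
\end{thm}

Meier shows that the $p$-completions of his spectra are fp-spectra in the sense of Mahowald and Rezk \cite{MR}. The analogue is Theorem \ref{thm:fp}.

\begin{thm}\label{thm:B}
The spectrum $\taf(X)$ is complex orientable and has fp-type exactly $n$. Its homotopy ring is a finitely generated module over $\Z_p[v_1,\dots,v_n]$. Thus even connective $E_\infty$-rings of fp-type $n$ exist at every prime $p\geq n+2$.
\end{thm}

The main application, Theorem \ref{thm:main}, makes no mention of Shimura varieties. It says that the obstructions of Lawson and Senger disappear if one allows finitely many copies of $\BPn$ in place of one.

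\begin{thm}\label{thm:C}
Let $n\geq 2$ and let $F$ be an imaginary quadratic field. For all but finitely many primes $p$ that split in $F$, there are integers $0=d_1\leq\dots\leq d_r$ such that
\[\bigoplus_{j=1}^r\Sigma^{2d_j}\BPn^\wedge_p\]
admits an $E_\infty$-ring structure. In particular, for each $n$ such a sum exists for a set of primes of density one, which contains all sufficiently large $p\equiv1\pmod 4$.
\end{thm}

At these primes, the thick subcategory generated by $\BPn^\wedge_p$ is therefore generated by an $E_\infty$-ring. The two spectra also define the same injective class. So from $E_2$ onwards, the $\BPn^\wedge_p$-based Adams spectral sequence of the sphere is that of a cosimplicial $E_\infty$-ring. We know of no earlier example of an even $E_\infty$-ring of fp-type $n\geq 4$.

Besides Lurie's realization theorem, the proofs rest on three vanishing theorems due to others:
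\begin{itemize}
\item Raynaud's form of Kodaira vanishing \cite{DI}. Methods of this kind were applied to Shimura varieties, in much greater generality, by Lan and Suh \cite{LS}.
\item The vanishing of certain odd-degree $\Ext$-groups for $\BPn$, due to Angeltveit--Lind \cite{AL} and Lee \cite{Lee}. Lee uses it to split $\tmf$ at primes $p\geq5$, and that argument is the model for Section \ref{sec:criterion}.
\item The computation by Schneider and Stuhler \cite{SS} of the Betti numbers of quotients of Drinfeld's upper half space. Related vanishing results for Shimura varieties are due to Clozel \cite{Cl}.
\end{itemize}
We do not settle what happens for $p\leq n+1$, and we give no bound on the exceptional primes in Theorem \ref{thm:C}.

\subsection*{Conventions and notation}
Throughout, $p$ is an odd prime and $n\geq2$. We work $\infty$-categorically, write $\otimes$ for the smash product and write $\Sph_p$ for the $p$-complete sphere. A $p$-complete $E_\infty$-ring is an $\Sph_p$-algebra in an essentially unique way. The homology and cohomology of spectra have $\F_p$-coefficients, and $\A$ is the Steenrod algebra. The $v_h\in\pi_{2p^h-2}BP$ are the Hazewinkel generators, and $v_0=p$. We put
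\[P=\Z_p[v_1,\dots,v_n],\qquad I=(p,v_1,\dots,v_n).\]

For a projective $\Z_p$-scheme $X$, we denote the special fiber by $X_0$ and the $p$-adic completion by $\widehat X$. Coherent sheaves on $X$ and $\widehat X$, and their cohomology, are identified by formal GAGA. Tensor powers of a line bundle $\omega$ are written $\omega^k$.

\section{The construction of connective topological automorphic forms}
This section proves Theorem \ref{thm:A}. We first introduce a variant of the connective cover for spectra with $\mu$-action. We then bound the weights in which a Shimura variety can have higher cohomology, and finally combine the two.

\subsection{The weighted connective cover}
Let $\CC=\mathrm{Fun}(B\mu,\Mod_{\Sph_p})$, with the pointwise tensor product. An element $x$ of a $\Z_p[\mu]$-module has \emph{weight} $a$ if $\zeta\cdot x=\zeta^ax$ for all $\zeta\in\mu$. We always represent weights by integers $0\leq a\leq p-2$.

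The ring $\Z_p[\mu]$ is a product of $p-1$ copies of $\Z_p$. Its idempotents split the compact generator $\Sph_p[\mu]$ of $\CC$ into summands $\Sph(a)$. Here $\Sph(a)$ has underlying module $\Sph_p$, and it corepresents the weight-$a$ part of $\pi_*$. Hence $\CC$ is a product of $p-1$ copies of $\Mod_{\Sph_p}$. Every $M\in\CC$ splits naturally as
\[M\simeq M_0\oplus\dots\oplus M_{p-2},\]
where $\pi_*M_a$ is the weight-$a$ part of $\pi_*M$. This is the mechanism behind the Adams splitting of $p$-complete $K$-theory. We have $M_0\simeq M^{h\mu}$. Moreover $\Sph(a)\otimes_{\Sph_p}\Sph(b)\simeq\Sph(c)$, where $c$ is the remainder of $a+b$ modulo $p-1$.

\begin{defi}
An object $M\in\CC$ is \emph{weighted connective} if $M_a$ is $2a$-connective for all $0\leq a\leq p-2$. The \emph{weighted connective cover} of an arbitrary $M\in\CC$ is
\[\tau^wM=\bigoplus_{a=0}^{p-2}\tau_{\geq 2a}M_a.\]
\end{defi}

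\begin{lemma}\label{lem:cover}
For $R\in\CAlg(\CC)$, the map $\tau^wR\to R$ refines naturally to a map in $\CAlg(\CC)$. Every map in $\CAlg(\CC)$ from a weighted connective algebra to $R$ factors through it, uniquely up to contractible choice.
\end{lemma}
\begin{proof}
The unit $\Sph(0)$ is weighted connective. If $M$ and $N$ are weighted connective, then $M_a\otimes_{\Sph_p} N_b$ is $2(a+b)$-connective and is concentrated in a weight $c\leq a+b$. So the weighted connective objects form a symmetric monoidal full subcategory of $\CC$. Its inclusion has right adjoint $\tau^w$. By \cite[Section 7.3.2]{HA}, this adjunction induces one on commutative algebras.
\end{proof}

\subsection{The cohomology of versal families}
We isolate the properties of Shimura varieties that will be needed.

\begin{defi}
A \emph{versal family of height $n$} is a nonempty smooth projective $\Z_p$-scheme $X$, together with a $p$-divisible group $\G$ on $\widehat X$ of height $n$ and dimension $1$, such that:
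\begin{enumerate}[(1)]
\item at every point of $X(\overline{\F}_p)$, the group $\G$ is the universal deformation of its fiber;
\item the line bundle $\omega$ of invariant differentials of $\G$ is ample on $X_0$.
\end{enumerate}
A morphism $(X',\G')\to(X,\G)$ is an \'etale map $f\colon X'\to X$ with an isomorphism $\G'\cong f^*\G$.
\end{defi}

Let $\omega'$ be the bundle of invariant differentials of the Cartier dual $\G^\vee$. It has rank $n-1$. By Grothendieck--Messing theory, condition (1) says that the Kodaira--Spencer map
\begin{equation}\label{eq:KS}
\omega\otimes\omega'\to\Omega^1_{X_0}
\end{equation}
is an isomorphism on $X_0$. In particular $X_0$ has pure dimension $n-1$.

\begin{lemma}\label{lem:canonical}
Suppose that $(X,\G)$ satisfies (1). There is a line bundle $\delta$ of finite order on $X_0$ such that
\[\det\omega'\cong\omega\otimes\delta^{-1}\qquad\text{and}\qquad\Omega^{n-1}_{X_0}\cong\omega^n\otimes\delta^{-1}.\]
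\end{lemma}
\begin{proof}
Let $\mathcal H$ be the value on $X_0$ of the Dieudonn\'e crystal of $\G$ \cite{BBM}, and put $\delta=\det\mathcal H$. The Hodge filtration
\[0\to\omega\to\mathcal H\to(\omega')^\vee\to0\]
gives the first isomorphism. The second follows by taking determinants in \eqref{eq:KS}. Frobenius and Verschiebung give the conjugate filtration
\[0\to(\mathcal H/\omega)^{(p)}\to\mathcal H\to\omega^{(p)}\to0,\]
where $(p)$ denotes pullback along the absolute Frobenius. Thus $\delta\cong\delta^{p}$.
\end{proof}

\begin{prop}\label{prop:vanishing}
Let $X$ be a versal family of height $n$, and let $p\geq n-1$.
\begin{enumerate}[(a)]
\item If $k>n$, then $H^i(X_0;\omega^k)=0$ and $H^i(X;\omega^k)=0$ for all $i>0$. Moreover, the map $H^0(X;\omega^k)\to H^0(X_0;\omega^k)$ is surjective.
\item If $k<0$, then $H^i(X_0;\omega^k)=0$ for all $i<n-1$.
\end{enumerate}
\end{prop}
\begin{proof}
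Let $Y$ be a smooth projective $\F_p$-scheme of pure dimension $d\leq p$ that lifts to $\Z/p^2$, and let $L$ be an ample line bundle on $Y$. Raynaud's theorem \cite[Corollaire 2.8]{DI} says that
\[H^i(Y;\Omega^d_Y\otimes L)=0\ \text{ for } i>0,\qquad H^i(Y;L^{-1})=0\ \text{ for } i<d.\]
This applies to $Y=X_0$ and gives (b).

By Lemma \ref{lem:canonical}, we have $\omega^k\cong\Omega^{n-1}_{X_0}\otimes\omega^{k-n}\otimes\delta$. The bundle $\omega^{k-n}\otimes\delta$ is ample for $k>n$, so the first claim of (a) follows. The $\Z_p$-module $H^i(X;\omega^k)$ is finitely generated, and its reduction modulo $p$ embeds into $H^i(X_0;\omega^k)$. Hence it vanishes for $i>0$. The case $i=1$ gives the surjectivity.
\end{proof}

\begin{construction}\label{constr:Shimura}
We recall the Shimura varieties of \cite{Ko} and \cite{BL} in the case of a division algebra. Fix the following data:
\begin{itemize}
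\item an imaginary quadratic field $F$;
\item a central division algebra $B$ over $F$ of dimension $n^2$, with a positive involution $*$ of the second kind;
\item an element $\beta\in B^\times$ with $\beta^*=-\beta$, such that the group $G$ of $B$-linear similitudes of the alternating form $\mathrm{tr}_{B/\Q}(x\beta y^*)$ on $B$ has signature $(1,n-1)$;
\item a $*$-stable $\OO_F$-order $\OO_B$, an $\OO_B$-lattice $\Lambda\subset B$, and a neat compact open subgroup $K\subset G(\mathbb A_f)$ that stabilizes $\Lambda\otimes\widehat\Z$.
\end{itemize}
Call $p$ \emph{good} if it splits in $F$, if $\OO_B\otimes\Z_p\cong M_n(\Z_p)\times M_n(\Z_p)$, if $\Lambda\otimes\Z_p$ is self-dual, and if $K=K_pK^p$ with $K_p$ the full stabilizer of $\Lambda\otimes\Z_p$. All but finitely many split primes are good.

For good $p$, choose an embedding $\OO_F\to\Z_p$. The associated moduli problem classifies polarized abelian schemes $A$ of dimension $n^2$ with $\OO_B$-action and $K^p$-level structure. It is represented by a smooth projective $\Z_p$-scheme $X$ \cite[Section 5]{Ko}. For a suitable integer $N$ and all good $p\nmid N$, the scheme $X$ is the base change of a single smooth projective $\OO_F[\frac1N]$-scheme $\mathcal X$ \cite[Sections 1.4, 5.3.3 and 7.2]{Lan}. Morita equivalence and the polarization give a decomposition
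\begin{equation}\label{eq:decomp}
A[p^\infty]\cong\G^{n}\times(\G^\vee)^{n}
\end{equation}
over $\widehat X$, where $\G$ has height $n$ and dimension $1$.
\end{construction}

\begin{prop}\label{prop:Shimura}
For every good prime $p$, the pair $(X,\G)$ is a versal family of height $n$. Every prime $p$ is good for some choice of data.
\end{prop}
\begin{proof}
Condition (1) follows from the Serre--Tate theorem; see \cite[Chapter 7]{BL}. The Hodge bundle $\det\omega_A$ is ample because $X$ is proper \cite[Theorem 7.2.4.1]{Lan}. By \eqref{eq:decomp} and Lemma \ref{lem:canonical}, its restriction to $X_0$ is $\omega^{2n}\otimes\delta^{-n}$. As $\delta$ has finite order, $\omega$ is ample on $X_0$.

For the second claim, take any $F$ in which $p$ splits, and another prime $\ell$ that splits in $F$. Let $B$ have invariants $\frac1n$ and $-\frac1n$ at the two places above $\ell$, and invariant $0$ elsewhere. By Albert's classification \cite[Section 21]{Mu}, it has a positive involution $*$ of the second kind. The signature condition defines a nonempty open subset of $(B\otimes\mathbb R)^{*=-1}$, so some rational $\beta$ satisfies it.

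The involution interchanges the two factors of $B\otimes\Q_p\cong M_n(\Q_p)\times M_n(\Q_p)$. In the first factor, choose a maximal order and a lattice stable under it. In the second, use the image of the order under $*$ and the dual lattice. Now choose $\OO_B$ and $\Lambda$ with these completions at $p$, and take $K^p$ small.
\end{proof}

\subsection{The spectrum $\taf(X)$}
We use Lurie's theorem in the following form. It is stated in \cite[Theorem 8.1.4]{BL}, and a proof based on \cite{Lu} is given in \cite{Da}. Consider the pairs $(U,\G|_U)$, with $U$ an open formal subscheme of a versal family. There is a sheaf $\OO^{top}$ of $p$-complete $E_\infty$-rings on such pairs, functorial for \'etale maps together with isomorphisms of the $p$-divisible groups. For affine $U$, the ring spectrum $\OO^{top}(U)$ is Landweber exact, its formal group is that of $\G$, and there are natural multiplicative isomorphisms
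\[\pi_{2k}\OO^{top}(U)\cong\omega^k(U),\qquad\pi_{2k+1}\OO^{top}(U)=0.\]
By definition, $\TAF(X)=\OO^{top}(\widehat X)$.

The group $\mu\subset\Z_p^\times$ acts on $\G$ over the identity of $X$, and this action commutes with all morphisms of pairs. So $\OO^{top}$ takes values in $\CAlg(\CC)$. After composing the action with inversion if necessary, $\zeta\in\mu$ acts on $\pi_{2k}\OO^{top}(U)$ by $\zeta^k$ for affine $U$.

\begin{defi}
For a versal family $X$, put $\taf(X)=\tau^w\TAF(X)$.
\end{defi}

By Lemma \ref{lem:cover}, this is a contravariant functor from versal families to $\CAlg(\CC)$. Change of level and prime-to-$p$ Hecke translations are morphisms of versal families, because prime-to-$p$ isogenies induce isomorphisms of $p$-divisible groups. Theorem \ref{thm:A} is therefore a consequence of the next result.

\begin{thm}\label{thm:taf}
Let $X$ be a versal family of height $n$, and let $p\geq n+2$. Then $\taf(X)$ has no odd homotopy groups, and the composite
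\[\pi_{2*}\taf(X)\to\pi_{2*}\TAF(X)\to H^0(X;\omega^*)\]
is a ring isomorphism onto $M_*(X)$. Any other map $R\to\TAF(X)$ in $\CAlg(\CC)$ with these two properties factors through an essentially unique equivalence $R\simeq\taf(X)$.
\end{thm}
\begin{proof}
A finite affine open cover of $\widehat X$ gives a $\mu$-equivariant spectral sequence
\[H^i(X;\omega^k)\Rightarrow\pi_{2k-i}\TAF(X)\]
with finitely many lines. The weight of $H^i(X;\omega^k)$ is the remainder of $k$ modulo $p-1$. Fix $0\leq a\leq p-2$ and consider the summand of weight $a$, that is, the terms with $k\equiv a\pmod{p-1}$.

Suppose that such a term has $i>0$ and $k>a$. Then $k\geq p-1>n$, and the term vanishes by Proposition \ref{prop:vanishing}(a). This has two consequences.

First, only the zero-line contributes to total degrees $2k-i\geq2a$, since a term in these degrees with $i>0$ has $k>a$. Second, no differential leaves $H^0(X;\omega^k)$ for $k\geq a$, since differentials preserve the weight and strictly increase both $i$ and $k$. Thus the edge map is an isomorphism
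\[\pi_*\tau_{\geq2a}\TAF(X)_a\cong\bigoplus_{m\geq0}H^0(X;\omega^{a+m(p-1)}).\]
Summing over $a$ gives $M_*(X)$. The edge map is multiplicative, being given by restriction to affine opens.

If $R$ is as in the last assertion, then $\zeta$ acts on $\pi_{2k}R$ by $\zeta^k$. Hence $R$ is weighted connective. Lemma \ref{lem:cover} provides an essentially unique map $R\to\taf(X)$ over $\TAF(X)$, and this map is an isomorphism on homotopy groups.
\end{proof}

\begin{remark}
For $n=2$, the group $H^1(X;\omega)$ has weight $1$ and lies in degree $1<2$. So the weighted connective cover removes the same group as the construction in \cite{Me}. That construction also works at the primes $2$ and $3$, whereas our argument needs $p\geq n+2$. For example, if $\delta$ is trivial and $p=n+1$, then $H^{n-1}(X_0;\omega^{p-1})\neq0$ by Serre duality.
\end{remark}

\section{All $\taf(X)$ are fp-spectra}
From now on, $X$ is a versal family of height $n$ and $p\geq n+2$. We show that $\pi_*\taf(X)$ is finite over $P$. The bound on the degrees of its generators will be needed again in Section \ref{sec:splittings}.

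Since $\taf(X)$ is even and $p$-complete, there is a map of homotopy ring spectra $BP\to\taf(X)$. We fix one. It makes $\pi_*\taf(X)$ a $P$-algebra and provides sections $v_h\in H^0(X;\omega^{p^h-1})$. The common zero locus of $v_1,\dots,v_h$ in $X_0$ is the locus where the formal group of $\G$ has height greater than $h$. In particular, $v_1,\dots,v_n$ have no common zero on $X_0$.

For $J\subset\{1,\dots,n\}$, put $e_J=\sum_{h\in J}(p^h-1)$. For every $k\in\Z$, the Koszul complex of $v_1,\dots,v_n$ is then an exact complex
\begin{equation}\label{eq:Koszul}
0\to\mathcal K_n\to\dots\to\mathcal K_1\to\mathcal K_0=\omega^k\to0,\qquad \mathcal K_j=\bigoplus_{|J|=j}\omega^{k-e_J},
\end{equation}
of sheaves on $X_0$. We set $D=2(p+p^2+\dots+p^n)$. Since $p\leq(p-1)^2$, we have
\begin{equation}\label{eq:D}
D<\frac{2p^{n+1}}{p-1}\leq2p^n(p-1)=|v_{n+1}|-|v_n|.
\end{equation}

\begin{lemma}\label{lem:generators}
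The $P$-module $\pi_*\taf(X)$ is generated by finitely many elements of degree at most $D$. For every $m>n$, the element $v_m$ lies in $(v_1,\dots,v_n)^2\cdot\pi_*\taf(X)$.
\end{lemma}
\begin{proof}
Let $2k>D$. Then $k-e_J>n$ for all $J$, so the terms of \eqref{eq:Koszul} have no higher cohomology by Proposition \ref{prop:vanishing}(a). Hence $H^0(\mathcal K_1)\to H^0(\mathcal K_0)$ is surjective. By the same proposition, all sections of $\mathcal K_1$ lift to $X$. It follows that $\pi_{2k}\taf(X)$ is contained in $I\cdot\pi_*\taf(X)$. Each homotopy group is finitely generated over $\Z_p$, so the first claim follows from Nakayama's lemma and induction on the degree.

Now write $v_m=\sum f_jx_j$ with $f_j\in P$ homogeneous and $|x_j|\leq D$. By \eqref{eq:D} we have $|f_j|>|v_n|$. So every monomial of $f_j$ has at least two factors among $v_1,\dots,v_n$.
\end{proof}

Following \cite{MR}, a $p$-complete connective spectrum $R$ has \emph{fp-type at most $n$} if the total homotopy $\pi_*(R\otimes V)$ is finite for a finite $p$-local spectrum $V$ of type $n+1$. Its fp-type is the least such $n$.

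\begin{thm}\label{thm:fp}
The spectrum $\taf(X)$ has fp-type $n$.
\end{thm}
\begin{proof}
Put $R=\taf(X)$ and let $V$ be finite of type $n+1$. The $P$-module $\pi_*(R\otimes V)$ is finitely generated by Lemma \ref{lem:generators}. For $0\leq h\leq n$, we have $v_h^{-1}BP\otimes V=0$. As $v_h^{-1}R$ is a homotopy module over $v_h^{-1}BP$, also $v_h^{-1}R\otimes V=0$. Thus $\pi_*(R\otimes V)$ is killed by a power of $I$, and so it is finite.

Since $\omega$ is ample and $X_0$ is projective of dimension $n-1$, the sections $v_1,\dots,v_{n-1}$ have a common zero. Let $U$ be an affine neighborhood of it. Then $\OO^{top}(U)$ is Landweber exact of height $n$, so it is not $K(n)$-acyclic. It receives a ring map from $R$, so $R$ is not $K(n)$-acyclic either. Hence $\pi_*(R\otimes V')$ is infinite for every finite $V'$ of type $n$.
\end{proof}

Together with Proposition \ref{prop:Shimura}, this proves Theorem \ref{thm:B}.

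\section{Splittings}\label{sec:splittings}
Meier splits $\tmf_1(N)$ into standard pieces under the hypothesis that weight-one forms lift from characteristic $p$ \cite[Section 5]{Me}. We prove an analogue for each summand $\taf(X)_a$. We then verify its hypotheses for the summand $\taf(X)_0$, which is an $E_\infty$-ring, on suitable Shimura varieties.

\subsection{Recognizing sums of copies of $\BPn$}\label{sec:criterion}
We need the following special case of \cite[Theorem 1.3]{Lee}, which Lee attributes to Angeltveit and Lind \cite{AL}.

\begin{thm}\label{thm:Lee}
For odd $p$, the group $\Ext^{s,t}_{\A}(H^*\BPn,H^*\BPn)$ vanishes whenever $t-s$ is odd and $t-s>1-2p^{n+1}$.
\end{thm}

Here $\Ext^{s,t}$ contributes to maps $\Sigma^{t-s}\BPn\to\BPn^\wedge_p$.

\begin{prop}\label{prop:criterion}
Let $R$ be a connective $p$-complete $E_\infty$-ring with a map of homotopy ring spectra $BP\to R$. Assume that $v_m\in(v_1,\dots,v_n)^2\cdot\pi_*R$ for all $m>n$. Let $M$ be an $R$-module such that $\pi_*M$ is free over $P$ on classes $x_1,\dots,x_r$ of even degrees $0\leq|x_j|<|v_{n+1}|$. Then there is an equivalence of spectra
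\[M\simeq\bigoplus_{j=1}^r\Sigma^{|x_j|}\BPn^\wedge_p.\]
\end{prop}
\begin{proof}
We first identify the comodule $H_*M$ and then realize the identification. We use the standard descriptions (see \cite{Ra} and \cite[Section 2]{Lee})
\[H_*BP=\F_p[\bar\xi_1,\bar\xi_2,\dots],\qquad H_*\BPn=H_*BP\otimes\Lambda(\bar\tau_{n+1},\bar\tau_{n+2},\dots)\]
as subcomodule algebras of the dual Steenrod algebra $\A_*$.

\emph{Step 1: the map $H_*BP\to H_*R$ extends to a comodule map $\phi\colon H_*\BPn\to H_*R$.}
Let $m>n$. The subcomodule $H_*BP\oplus\F_p\{\bar\tau_m\}$ of $\A_*$ defines an extension class
\[a_m\in\Ext^{1,2p^m-1}_{\A_*}(\F_p,H_*BP)\cong\F_p.\]
This class is nonzero, because $\A_*$ has no comodule primitives in positive degree. So it detects a unit multiple of $v_m$ in the Adams spectral sequence of $BP$.

Each of $v_1,\dots,v_n$ has positive Adams filtration. By our assumption, $v_m$ thus has Adams filtration at least $2$ in $\pi_*R$. No differential hits the $1$-line, so $a_m$ maps to zero in $\Ext^1_{\A_*}(\F_p,H_*R)$. This means that $H_*BP\to H_*R$ extends to a comodule map on $H_*BP\oplus\F_p\{\bar\tau_m\}$.

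As $p$ is odd, $H_*\BPn$ is the free graded commutative $H_*BP$-algebra on the $\bar\tau_m$ with $m>n$. The chosen extensions therefore define an algebra map $\phi$. It commutes with the coactions on algebra generators, and hence everywhere.

\emph{Step 2: the homology of $M$.}
Put $Y=\bigoplus_j\Sigma^{|x_j|}\BPn$. The Hurewicz images $h(x_j)\in H_*M$ are primitive. So the formula $y\mapsto\phi(y)h(x_j)$ on the $j$-th summand defines a comodule map
\[\Phi\colon H_*Y\to H_*M.\]
We claim that it is an isomorphism.

Let $Q_m=BP/(p,v_1,\dots,v_m)$, so that $H\F_p$ is the colimit of the $Q_m$. We have $BP_*M\cong(\pi_*M)[t_1,t_2,\dots]$ with $|t_i|=|\bar\xi_i|$. On this module, the actions of $v_h$ through $BP$ and through $R$ agree modulo $(p,\dots,v_{h-1})$. Hence the sequence $p,v_1,\dots,v_n$, acting through $BP$, is regular on $BP_*M$, and
\begin{equation}\label{eq:Qn}
(Q_n)_*M\cong(\pi_*M/I)[t_1,t_2,\dots].
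\end{equation}
Now use the cofiber sequences $\Sigma^{|v_m|}Q_{m-1}\to Q_{m-1}\to Q_m$ for $m>n$. They bound the Poincar\'e series of $H_*M$, coefficientwise, by that of \eqref{eq:Qn} multiplied by $\prod_{m>n}(1+z^{|v_m|+1})$. This product is the Poincar\'e series of $H_*Y$. It thus suffices to show that $\Phi$ is injective.

The map $(Q_n)_*M\to H_*M$ is an isomorphism in degrees below $|v_{n+1}|$. By \eqref{eq:Qn}, the classes $h(x_j)$ are therefore linearly independent. The primitives of $H_*Y$ are spanned by the bottom classes of its summands, so $\Phi$ is injective on primitives. A nonzero element of least degree in $\ker\Phi$ would be primitive. Hence $\Phi$ is injective.

\emph{Step 3: realization.}
The spectrum $M$ is connective and $p$-complete, so it is the limit of its mod $p$ Adams tower. The obstructions to realizing $\Phi$ by a map $Y\to M$ lie in the groups $\Ext^{s,s-1}_{\A}(H^*M,H^*Y)$ with $s\geq2$; see for example \cite{Bo}. By Step 2, each of these is a sum of groups
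\[\Ext^{s,t}_{\A}(H^*\BPn,H^*\BPn)\qquad\text{with}\quad t-s=-1+|x_j|-|x_i|.\]
This number is odd and greater than $-1-|v_{n+1}|=1-2p^{n+1}$. So the groups vanish by Theorem \ref{thm:Lee}. The resulting map $Y\to M$ is a homology isomorphism of connective spectra, and thus an equivalence after $p$-completion.
\end{proof}

\subsection{Splitting the summands of $\taf(X)$}
Each summand $\taf(X)_a$ is a module over the $E_\infty$-ring $\taf(X)_0=\taf(X)^{h\mu}$. This ring is even, so we may assume that our map $BP\to\taf(X)$ factors through it. The $v_h$ have weight $0$, and therefore Lemma \ref{lem:generators} holds for each summand separately.

\begin{thm}\label{thm:splitting}
Let $X$ be a versal family of height $n$, let $p\geq n+2$, and let $0\leq a\leq p-2$. Assume that
\begin{enumerate}[(i)]
\item $H^i(X_0;\omega^a)=0$ for $0<i<n-1$, and
\item $H^0(X;\omega^a)\to H^0(X_0;\omega^a)$ is surjective.
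\end{enumerate}
Then $\taf(X)_a$ is a finite sum of even suspensions of $\BPn^\wedge_p$. Both assumptions hold if $a>n$, and (ii) holds if $a=0$.
\end{thm}
\begin{proof}
Put $M=\taf(X)_a$. An integer $k\neq a$ with $k\equiv a\pmod{p-1}$ satisfies $k<0$ or $k>n$. By Proposition \ref{prop:vanishing}, conditions (i) and (ii) thus hold with any such $k$ in place of $a$. In particular,
\[\pi_*M/p\cong\bigoplus_{k\equiv a}H^0(X_0;\omega^k),\]
where the terms with $k<0$ vanish.

For $k\equiv a$, consider the hypercohomology spectral sequence
\[E_1^{-j,i}=H^i(X_0;\mathcal K_j)\Rightarrow0\]
of the exact complex \eqref{eq:Koszul}. It is concentrated in the rows $i=0$ and $i=n-1$, and in the columns $0\leq j\leq n$. The only possible differential between the two rows is
\[d_n\colon E_n^{-n,n-1}\to E_n^{0,0}.\]
So the row $i=0$ is exact at every $j>0$.

Summed over all $k\equiv a$, this row is the Koszul complex of $v_1,\dots,v_n$ on $\pi_*M/p$. Its homology is $\mathrm{Tor}^{P/p}_*(\F_p,\pi_*M/p)$. Hence the graded module $\pi_*M/p$ is free over $P/p$. Since $\pi_*M$ is finitely generated and $p$-torsionfree, it is free over $P$.

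By Lemma \ref{lem:generators} and \eqref{eq:D}, a homogeneous basis of $\pi_*M$ lies in even degrees between $0$ and $D<|v_{n+1}|$. The same lemma shows that $R=\taf(X)_0$ satisfies the assumption of Proposition \ref{prop:criterion}. That proposition gives the splitting.

For $a>n$, the assumptions follow from Proposition \ref{prop:vanishing}(a). For $a=0$, condition (ii) holds because $X$ is smooth and proper, so that the formation of $H^0(X;\OO_X)$ commutes with base change.
\end{proof}

\subsection{Commutative sums of copies of $\BPn$}
It remains to find versal families with $H^i(X_0;\OO)=0$ for $0<i<n-1$. We do this first in characteristic zero, using uniformization at an auxiliary prime.

Let $F$ be any imaginary quadratic field and let $\ell$ be a prime that splits in $F$. As in the proof of Proposition \ref{prop:Shimura}, choose $(B,*,\beta)$ such that $B$ has invariants $\pm\frac1n$ above $\ell$. Let $K=K_\ell K^\ell$, where $K_\ell$ is the unique maximal compact subgroup of $G(\Q_\ell)$ and $K^\ell$ is sufficiently small. Choose a $*$-stable order and a lattice stable under this order and under $K$. Let $\mathcal X/\OO_F[\frac1N]$ be the resulting scheme from Construction \ref{constr:Shimura}.

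\begin{prop}\label{prop:uniform}
For all but finitely many maximal ideals $\mathfrak p$ of $\OO_F[\frac1N]$, the fiber $\mathcal X_{\mathfrak p}$ satisfies $H^i(\mathcal X_{\mathfrak p};\OO)=0$ for $0<i<n-1$.
\end{prop}
\begin{proof}
Let $\Omega$ be Drinfeld's upper half space of dimension $n-1$ over $\Q_\ell$, that is, the complement of the rational hyperplanes in $\mathbb P^{n-1}$. Our choices of $B$ and $K_\ell$ are those of the uniformization theorem of Rapoport--Zink \cite[Theorem 6.50]{RZ} and Varshavsky \cite{Va}. It says that, for a suitable embedding $F\to\mathbb C_\ell$, the analytification of $\mathcal X_{\mathbb C_\ell}$ is a finite disjoint union of quotients $\Gamma\backslash\Omega_{\mathbb C_\ell}$. Here the groups $\Gamma\subset\mathrm{PGL}_n(\Q_\ell)$ are discrete, cocompact and torsionfree.

By Schneider--Stuhler \cite[Section 5]{SS}, such a quotient has the same Betti numbers as $\mathbb P^{n-1}$ in every degree $i\neq n-1$. The same is then true for each connected component $Z$ of $\mathcal X_{\mathbb C}$. Let $0<i<n-1$. If $i$ is odd, $H^i(Z;\mathbb C)$ vanishes. If $i$ is even, it is spanned by a power of an ample class, which has Hodge type $(\frac i2,\frac i2)$. In both cases, the Hodge decomposition gives $H^i(Z;\OO)=0$.

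The groups $H^j(\mathcal X;\OO)$ are finitely generated $\OO_F[\frac1N]$-modules. After enlarging $N$, they are all free, and their formation then commutes with base change. For $0<j<n-1$ they have rank zero by the previous paragraph.
\end{proof}

\begin{thm}\label{thm:main}
Let $n\geq2$ and let $F$ be an imaginary quadratic field. For all but finitely many primes $p$ that split in $F$, there is a versal family $X$ of height $n$ such that the $E_\infty$-ring $\taf(X)^{h\mu}$ is equivalent, as a spectrum, to
\[\bigoplus_{j=1}^r\Sigma^{2d_j}\BPn^\wedge_p,\qquad 0=d_1\leq\dots\leq d_r\leq p+\dots+p^n.\]
For fixed $n$, the primes at which such an $X$ exists have density one.
\end{thm}
\begin{proof}
Take $\mathcal X$ as above. Discard the finitely many split primes that divide $N$, are less than $n+2$, are not good, or lie below one of the exceptional ideals of Proposition \ref{prop:uniform}. For each remaining split prime $p$, the base change $X=\mathcal X_{\Z_p}$ is a versal family by Proposition \ref{prop:Shimura}. It satisfies the assumptions of Theorem \ref{thm:splitting} for $a=0$, which gives the splitting. The upper bound on the $d_j$ comes from Lemma \ref{lem:generators}. We have $d_1=0$ because $H^0(X;\OO_X)\neq0$.

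For the last claim, apply this to the fields $\Q(\sqrt{-q_1}),\dots,\Q(\sqrt{-q_s})$, where $q_1,\dots,q_s$ are distinct primes. The primes that split in none of these fields have density $2^{-s}$, and $s$ is arbitrary.
\end{proof}

\end{document}
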